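\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\pers}{\mathsf{pers}}
\newcommand{\supp}{\mathsf{supp}}

\title{Estimating Distances Between Persistence Diagrams\\ from Few Template Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Template functions turn a persistence diagram into a vector of sums over its points. With enough of them one can approximate any continuous function on a compact set of diagrams, but this does not say how long the vector must be. We study the length needed to retain the distance between diagrams with at most $n$ points on a $\Delta\times\Delta$ grid. For the $1$-Wasserstein distance and any fixed $\eta>0$, we show that $(\log\Delta)^{O(1)}$ random templates determine the distance within a factor $O((\log\Delta)^{1/2+\eta})$. The construction is a linear sketch for the planar earth mover's distance. To our knowledge it is the first polynomial improvement, in polylogarithmic space, on the classical factor $O(\log\Delta)$, which no embedding into $L_1$ can beat. For every exponent $1<p\le\infty$, including the bottleneck distance, we determine the best factor obtainable from $s$ bits of template features: for $3n\le\Delta\le n^{O(1)}$ it is $(n/s)^{1-1/p}$, up to logarithms.
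\end{abstract}

\section{Introduction}

A learning algorithm that receives its data through a feature map can use only the information that the map keeps. If the quantity to be learned varies in a Lipschitz manner, then it is enough to keep the metric. In this paper we ask how short a feature vector can be while still recording the distance between two persistence diagrams.

A persistence diagram is a multiset of points in the wedge $\W=\{(x,y)\mid 0\le x<y\}$, each point recording the birth and death of a homological feature. Perea, Munch and Khasawneh \cite{PMK} proposed to describe a diagram $D$ by numbers
\[
\nu_f(D)=\sum_{\xx\in D}f(\xx),
\]
where the \emph{template} $f$ is continuous and compactly supported in $\W$. They proved that polynomials in such features approximate every continuous function on a compact set of diagrams. Persistence images \cite{Adams} and the kernel of \cite{RHBK} are built from sums of the same kind.

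The approximation theorem rests on the fact that templates separate points, and it gives no rate. One template per grid point obviously suffices for diagrams on a grid. \textbf{Our goal} is to find out how much can be done with far fewer, when the templates are drawn at random before the data are seen and the features may be processed in any way.

\subsection{Our contribution}

Our main result concerns the $1$-Wasserstein distance. For every integer $r\ge1$ we construct $(\log\Delta)^{O(r)}$ templates that determine the distance between two diagrams on a $\Delta\times\Delta$ grid within a factor
\[
O\Big(r\,(\log\Delta)^{\frac12+\frac1{2^{r+1}-2}}\Big).
\]
The exponents for $r=2,3,4$ are $2/3$, $4/7$ and $8/15$. Letting $r$ grow slowly gives the factor $O(\sqrt{\log\Delta}\,\log\log\log\Delta)$. These statements follow from Theorem \ref{thm:main}, which gives a linear sketch for the transportation cost of an arbitrary signed measure on the grid, and hence a one-pass streaming algorithm for the planar earth mover's distance.

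The idea is as follows. Expand the measure in tent functions at all dyadic scales. The $\ell_1$ norm of the coefficients can exceed the cost by a factor $\log\Delta$, because mass that travels a short distance is charged again at every coarser scale. We use the absolute values of the coefficients as a guess for \emph{where} mass is moving. We then fit the direction and rate of the movement by a regression with two parameters per triangle, and charge only for the fit and its residual. The best fit is a martingale in the scale variable, and an entropy inequality bounds its total variation by roughly the square root of the number of scales. Finally, we arrange the regression in $r$ nested tiers, so that a sketch never has to look at more than $r$ widely separated scales at once.

Our second result settles the problem, up to logarithms, for the $p$-Wasserstein distances with $1<p\le\infty$ (Theorem \ref{thm:p}). A factor of order $K^{1-1/p}$ needs $\Omega(n/K)$ bits of template features, and $(n/K)\,\mathrm{polylog}(n\Delta)$ bits suffice. Thus $p=1$ is the only exponent for which short template vectors keep the metric up to logarithmic factors. For the bottleneck distance, which is the metric of \cite{PMK}, compressing a diagram by a factor $K$ costs a factor of about $K$ in accuracy.

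\subsection{Related work}

Work on feature maps for diagrams has mostly asked that the distance be recovered as the norm of a difference of features. In Hilbert space there are strong obstructions to this \cite{CB,BW,Wagner}. There are also positive results when the number of points is bounded, with guarantees that deteriorate as that number grows \cite{MV}. Pritchard and Weighill \cite{PW} relate these questions to Wasserstein spaces over the plane.

The other relevant literature concerns the earth mover's distance on the grid. Random quadtrees embed it into $\ell_1$ with distortion $O(\log\Delta)$ \cite{Charikar,IT}, which gives a sketch of polylogarithmic size with the same factor \cite{Indyk04}. Chen and Wang \cite{CW} adapt this method to diagrams. Naor and Schechtman \cite{NS} showed that some distortion is unavoidable, and Gartland and Ostrovskii \cite{GO} proved that the optimal distortion into $L_1$ is $\Theta(\log\Delta)$.

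Determining the trade-off between space and approximation for sketches is Question 7 of \cite{IITK}. The closest work to ours is that of Andoni, Do Ba, Indyk and Woodruff \cite{ABIW}, who obtain a factor $O(1/\varepsilon)$ in space $\Delta^\varepsilon$. In polylogarithmic space this trade-off gives $O(\log\Delta/\log\log\Delta)$. It is still the bound quoted in \cite{PSW}; better factors are known for sparse inputs \cite{BI}. On the negative side, constant size and constant approximation cannot be achieved together \cite{AKR}.

We borrow from \cite{ABIW} the idea of grouping scales into blocks that are handled exactly. There the costs of the blocks are added, whereas our regression accounts for cancellation between them. Our sampling lemma is a form of the precision sampling of Andoni, Krauthgamer and Onak \cite{AKO}. Nested product structures were used to bypass an $L_1$ barrier for a different metric in \cite{AIK}. The expansion in tents is the hierarchical basis of finite elements \cite{Yse}.

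\subsection{Outline}

Section \ref{sec:basics} fixes the model. Section \ref{sec:reg} defines the regression and compares its value with the transportation cost. Section \ref{sec:sketch} estimates this value from few linear measurements and proves the main theorem. Section \ref{sec:p} treats $p>1$, and Section \ref{sec:disc} lists what remains open.

\section{Basics}\label{sec:basics}

Throughout, $C$ denotes an absolute constant that may change from line to line. Distances and Lipschitz constants in the plane refer to $\|\cdot\|_\infty$.

\subsection{Template sketches}

Write $\pers(x,y)=y-x$. In a partial matching between two finite diagrams, a matched pair $\xx,\yy$ costs $\|\xx-\yy\|_\infty$ and an unmatched point $\xx$ costs $\pers(\xx)/2$. The distance $d_{W_p}$ is the least $\ell_p$ norm of the list of costs, so $d_{W_\infty}$ is the bottleneck distance.

Let $\DD(n,\Delta)$ be the set of diagrams with at most $n$ points, all with integer coordinates in $[0,\Delta]$. Any function on these grid points of $\W$ extends to a template, by placing a tent of radius $1/3$ at each of them.

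\begin{definition}
A \textbf{template sketch} on $\DD(n,\Delta)$ is a random list of templates $f_1,\dots,f_k$ taking integer values on the grid, together with a decoder. The decoder sees the random choices and the vectors $(\nu_{f_i}(D))_i$ and $(\nu_{f_i}(D'))_i$, and returns a number $\widehat d$. The sketch has \textbf{distortion} $A$ for a metric $d$ if, for each pair $D,D'$,
\[
d(D,D')\le\widehat d\le A\,d(D,D')
\]
with probability at least $2/3$. Its \textbf{size} is the number of bits needed to write down a feature vector.
\end{definition}

We count bits because a single real number of unlimited precision can encode a whole diagram. The following tool is due to Indyk \cite{Indyk06}.

\begin{lemma}\label{lem:l1}
Let $S$ have $O(\delta^{-2}\log(1/\alpha))$ rows of independent standard Cauchy variables, each rounded to the nearest multiple of $\delta$. For every vector $z$, with probability at least $1-\alpha$, the median absolute value of the entries of $Sz$ lies within $2\delta\|z\|_1$ of $\|z\|_1$.
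\end{lemma}

The rounding is harmless because it moves each entry of $Sz$ by at most $\delta\|z\|_1/2$. If a construction uses $Q$ Cauchy variables in all, then with probability $0.99$ none exceeds $100Q$ in absolute value. We declare failure otherwise, so that the matrices have bounded integer entries after scaling.

\subsection{The transport norm}

For a finitely supported signed measure $\sigma$ of total mass zero, put
\[
\|\sigma\|_W=\sup\{\sigma(\varphi)\mid \varphi:\R^2\to\R\text{ is $1$-Lipschitz}\}.
\]
By Kantorovich duality, this is the least cost of transporting $\sigma_+$ to $\sigma_-$. We identify diagrams with counting measures and write $*$ for reflection in the diagonal, a device also used in \cite{RHBK}.

\begin{lemma}\label{lem:reflect}
For finite diagrams, $\|(D-D^*)-(D'-D'^*)\|_W=2\,d_{W_1}(D,D')$.
\end{lemma}

\begin{proof}
The left side is the least cost of a perfect matching between $D\sqcup D'^*$ and $D'\sqcup D^*$. A partial matching of $D$ with $D'$ yields a perfect matching of twice the cost: take it and its reflection, and join each unmatched point to its mirror image.

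Conversely, a perfect matching induces two partial matchings of $D$ with $D'$, one from each side of the diagonal. A pair $\xx,\yy^*$ that crosses the diagonal has length at least $(\pers(\xx)+\pers(\yy))/2$. This pays for leaving $\xx$ unmatched in the first and $\yy$ unmatched in the second.
\end{proof}

\section{Regression across scales}\label{sec:reg}

Fix $\Delta\ge4$, an integer $r\ge 1$, and integers
\[
N=\lceil\log_2\Delta\rceil,\qquad \log_2N\le h\le N,\qquad m=\lceil N/h\rceil,\qquad L=(m+1)h .
\]
Note that $N\le L\le3N$. Let $\sigma$ be a signed measure of mass zero on $\{0,\dots,\Delta\}^2$. After scaling by $2^{-N}$ we regard it as a measure on $2^{-N}\Z^2\cap[0,1]^2$.

\subsection{Tents at all scales}

Choose $\xi$ uniformly from $2^{-L}\Z^2\cap[0,1)^2$. For $0\le j\le L$, let $M_j$ be the triangulation of the plane by the horizontal, vertical and slope one lines through $\xi+2^{-j}\Z^2$. Each $M_j$ refines $M_{j-1}$, and $M_L$ does not depend on $\xi$.

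The triangles of $M_L$ are called \emph{pixels}. A \emph{node of depth $a$}, for $0\le a\le m+1$, is a triangle of $M_{ah}$ contained in one of the boundedly many triangles of $M_0$ that meet $[-1,2]^2$. Nodes form a forest under inclusion.

For a vertex $v$ of $M_j$, let $\chi_{j,v}$ be the function that is affine on the triangles of $M_j$, equals $1$ at $v$, and vanishes at all other vertices. Put
\[
I_j\varphi=\sum_v\varphi(v)\chi_{j,v},\qquad d_{j,v}(\varphi)=2^j(\varphi-I_{j-1}\varphi)(v),
\]
so that
\begin{equation}\label{eq:detail}
I_j\varphi-I_{j-1}\varphi=2^{-j}\sum_v d_{j,v}(\varphi)\chi_{j,v}.
\end{equation}
The partial derivatives of $I_j\varphi$ are difference quotients of $\varphi$. Also, a vertex of $M_j$ is either a vertex of $M_{j-1}$ or the midpoint of one of its edges. Hence, for $1$-Lipschitz $\varphi$,
\begin{equation}\label{eq:bounds}
\|\nabla I_j\varphi\|_\infty\le1,\qquad |d_{j,v}(\varphi)|\le1 .
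\end{equation}

We share each tent coefficient of $\sigma$ equally among the pixels under the tent. For $h<j\le L$ and a pixel $t\subset\supp\chi_{j,v}$, define
\[
z(t,j,v)=\frac{2^{-j}\sigma(\chi_{j,v})}{6\cdot4^{L-j}},\qquad\text{and let}\qquad w(t)=\sum_{j,v}|z(t,j,v)| .
\]
The vector $z$ depends linearly on $\sigma$. Any function on pixels is extended additively to unions of pixels. If $z_R$ denotes the part of $z$ indexed by pixels in a node $R$, then $w(R)=\|z_R\|_1$.

We write $|\cdot|$ for the $\ell_1$ norm on $\R^2$. The next lemma provides a flow that is used only in the analysis.

\begin{lemma}\label{lem:flow}
There are vectors $u(t)\in\R^2$, not depending on $\xi$, such that $U:=\sum_t|u(t)|\le2\|\sigma\|_W$ and
\[
\sigma(\psi)=\sum_tu(t)\cdot\nabla\psi(t)
\]
for every continuous $\psi$ that is affine on pixels. Writing $|u|(A)=\sum_{t\subset A}|u(t)|$, we have
\begin{equation}\label{eq:coef}
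2^{-j}|\sigma(\chi_{j,v})|\le|u|(\supp\chi_{j,v})\qquad\text{and}\qquad\|z\|_1\le6NU .
\end{equation}
\end{lemma}

\begin{proof}
Route each pair in an optimal transport plan horizontally and then vertically along edges of $M_L$. This at most doubles the cost. The increment of $\psi$ along such an edge is its length times a partial derivative of $\psi$ on an adjacent pixel, and we assign the flow on the edge to that pixel.

The first inequality in \eqref{eq:coef} holds because $\|\nabla\chi_{j,v}\|_\infty\le2^j$. The second follows because each pixel lies under three tents of each scale, and there are $mh\le2N$ scales.
\end{proof}

\subsection{The regression}

To a node $R$ of depth $a<m$ we attach a linear functional $\sigma_R$ and an $\R^2$-valued linear functional $G_R$:
\begin{align*}
\sigma_R(\varphi)&=\sum_{(a+1)h<j\le(a+2)h}\ \sum_{t\subset R}\ \sum_v z(t,j,v)\,d_{j,v}(\varphi),\\
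G_R(\varphi)&=\sum_{t\subset R}w(t)\,\nabla\big(I_{(a+2)h}\varphi-I_{(a+1)h}\varphi\big)(t).
\end{align*}
Both are finitely supported and vanish on constants. By \eqref{eq:detail},
\begin{equation}\label{eq:split}
\sigma=\sigma\circ I_h+\sum_R\sigma_R .
\end{equation}
Thus $\sigma_R$ is what we observe in $R$ over one block of scales. For $\beta\in\R^2$, the functional $\beta\cdot G_R$ is what a flow $\beta w$ would contribute there.

We let $\beta$ vary on $r$ tiers. Put $\gamma_r=1/(2^{r+1}-2)$. We may assume that $r=1$ or $1/\gamma_r\le\log_2m$. Otherwise we decrease $r$ until this first holds; the new value satisfies $m^{\gamma_r}\le8$, so the bounds below imply those for the original value. Define
\[
\rho=\lceil m^{\gamma_r}\rceil,\qquad \ell_r=1,\qquad\ell_{i-1}=(\rho\,\ell_i)^2\quad(2\le i\le r).
\]
Then $\ell_1=\rho^{2^r-2}$, and therefore
\begin{equation}\label{eq:ell}
\sqrt m/\rho\le\ell_1\le m .
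\end{equation}

A node \emph{has tier $i$} if its depth is less than $m$ and divisible by $\ell_i$; a node can have several tiers. For a node $R$ of depth $a<m$, let $R^i$ be the node of depth $\ell_i\lfloor a/\ell_i\rfloor$ that contains it. Let $\delta=1/(C_0N^3)$, where $C_0$ is a large absolute integer, and let $\mathsf B=\delta\Z^2\cap[-1,1]^2$.

\begin{definition}
The \textbf{regression cost} of $z$ is
\begin{equation}\label{eq:E}
\EE(z)=\min\bigg[\sum_{i=1}^r\ \sum_{R\text{ of tier }i}\big|\beta_i(R)-\beta_{i-1}(R^{i-1})\big|\,w(R)+\sum_{R\text{ of tier }r}\big\|\sigma_R-\beta_r(R)\cdot G_R\big\|_W\bigg].
\end{equation}
The minimum is over all functions $\beta_i$ from nodes of tier $i$ to $\mathsf B$, and $\beta_0(R^0)$ means $0$.
\end{definition}

\begin{proposition}\label{prop:sound}
For every $\xi$ we have $\|\sigma\|_W\le\|\sigma\circ I_h\|_W+2\EE(z)$ and $\|\sigma\circ I_h\|_W\le2\|\sigma\|_W$.
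\end{proposition}

\begin{proof}
Let $\varphi$ be $1$-Lipschitz. By \eqref{eq:bounds}, $I_h\varphi$ is $2$-Lipschitz, which gives the second inequality.

For the first, take optimal $\beta_i$ and put $y_i(Q)=\beta_i(Q)-\beta_{i-1}(Q^{i-1})$ for $Q$ of tier $i$. Then $\beta_r(R)=\sum_iy_i(R^i)$. If $Q$ has tier $i$ and depth $a$, and $a'=\min(a+\ell_i,m)$, the following sum telescopes:
\[
\sum_{R\,:\,R^i=Q}G_R(\varphi)=\sum_{t\subset Q}w(t)\,\nabla\big(I_{(a'+1)h}\varphi-I_{(a+1)h}\varphi\big)(t).
\]
By \eqref{eq:bounds}, both coordinates of this vector are at most $2w(Q)$ in absolute value. Hence
\[
\sum_R\beta_r(R)\cdot G_R(\varphi)\le2\sum_i\sum_Q|y_i(Q)|\,w(Q).
\]
Adding the residuals $\sigma_R-\beta_r(R)\cdot G_R$ and using \eqref{eq:split} completes the proof.
\end{proof}

\subsection{An entropy inequality}

To bound $\EE(z)$ from above we will take $\beta$ to be the ratio $u/w$. The next lemma says that such a ratio cannot change much over many disjoint ranges of depths. It is a version of the familiar argument that combines the chain rule for entropy with Pinsker's inequality. We truncate the entropy so that it stays finite.

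Let $\mu$ be a nonnegative function on the pixels contained in nodes, and let $\|\mu\|$ and $\|w\|$ denote total masses. For $a\le a'$ put
\[
V_\mu(a,a')=\sum_R\ \sum_{T\subset R}\Big|\mu(T)-\frac{\mu(R)}{w(R)}\,w(T)\Big| .
\]
Here $R$ runs over nodes of depth $a$ with $w(R)>0$ and $\mu(R)\le w(R)$, and $T$ runs over nodes of depth $a'$.

\begin{lemma}\label{lem:entropy}
If $a_1\le a_1'\le a_2\le\dots\le a_k\le a_k'$ and $0<\theta\le1$, then
\[
\sum_{i=1}^kV_\mu(a_i,a_i')\le\Big(12\,k\,\log(3/\theta)\,\|\mu\|\,\big(2\|\mu\|+\theta\|w\|\big)\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By adding a small constant to $w$ and passing to the limit, we may assume $w>0$. Write $x_T=\mu(T)/w(T)$. Let $\Phi$ be the convex function on $[0,\infty)$ with $\Phi(0)=\Phi'(0)=0$, with $\Phi''(x)=1/(x+\theta)$ on $[0,2]$, and with $\Phi''=0$ beyond $2$. Then $0\le\Phi(x)\le x\log(3/\theta)$.

Put $B(x,y)=\Phi(x)-\Phi(y)-\Phi'(y)(x-y)\ge0$. We claim that
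\begin{equation}\label{eq:breg}
B(x,y)\ge\frac{(x-y)^2}{12(x+y+\theta)}\qquad(x\ge0,\ 0\le y\le1).
\end{equation}
For $x\le2$ this holds because $\Phi''\ge1/(x+y+\theta)$ between $x$ and $y$. For $x>2$ we have $B(x,y)\ge\frac13\int_1^2(x-s)\,ds\ge x/12$, which also suffices.

Let $P(a)$ be the sum of $w(T)\Phi(x_T)$ over the nodes of depth $a$. Since $x_R$ is the $w$-average of the $x_T$ with $T\subset R$,
\[
P(a')-P(a)=\sum_{R\text{ of depth }a}\ \sum_{T\subset R\text{ of depth }a'}w(T)B(x_T,x_R).
\]
So $P$ is nondecreasing, and it takes values in $[0,\|\mu\|\log(3/\theta)]$. Now sum over all pairs $(R,T)$ that occur in the $k$ quantities $V_\mu(a_i,a_i')$. By \eqref{eq:breg} and Cauchy--Schwarz,
\[
\sum w(T)|x_T-x_R|\le\Big(12\sum w(T)B(x_T,x_R)\Big)^{1/2}\Big(\sum w(T)(x_T+x_R+\theta)\Big)^{1/2}.
\]
The first sum on the right is at most $\|\mu\|\log(3/\theta)$, and the second is at most $k(2\|\mu\|+\theta\|w\|)$.
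\end{proof}

\subsection{The regression cost is small}

\begin{proposition}\label{prop:complete}
$\mathbb E_\xi\,\EE(z)\le C\,r\rho\sqrt{m\log N}\;\|\sigma\|_W$.
\end{proposition}

\begin{proof}
Call a node $R$ \emph{active} if $|u|(Q)\le w(Q)$ for every node $Q\supseteq R$. Put $\beta^*(R)=u(R)/w(R)$ if $R$ is active and $w(R)>0$, and $\beta^*(R)=0$ otherwise. Then $|\beta^*(R)|\le1$.

We evaluate the expression in \eqref{eq:E} at $\beta_i=\beta^*$ for all $i\ge1$. Rounding these values to $\mathsf B$ changes it by at most $C\delta rm\|w\|\le CU$, which we may ignore.

Apply Lemma \ref{lem:entropy} with $\theta=1/N$ to the positive and negative parts of the two coordinates of $u$. By \eqref{eq:coef}, for any $k$ non-overlapping ranges $[a_i,a_i']$,
\begin{equation}\label{eq:var}
\sum_{i=1}^k\ \sum_{\substack{R\text{ active}\\ \text{of depth }a_i}}\ \sum_{\substack{T\subset R\\ \text{of depth }a_i'}}\big|u(T)-\beta^*(R)w(T)\big|\le C\sqrt{k\log N}\;U .
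\end{equation}
(An active node with $w(R)=0$ carries no flow and contributes nothing.) We now bound the terms of \eqref{eq:E} in four groups.

\smallskip\emph{Tier $1$.} We have $|\beta^*(R)|w(R)\le|u|(R)$, and there are $\lceil m/\ell_1\rceil$ depths in this tier. By \eqref{eq:ell} the contribution is at most $2\rho\sqrt m\,U$.

\smallskip\emph{Tier $i\ge2$.} Fix an offset $0\le q<\ell_{i-1}/\ell_i$. Consider the nodes $T$ of tier $i$ that lie $q\ell_i$ levels below $R=T^{i-1}$. If $R$ is inactive, then so is $T$, and the term vanishes. If $R$ is active, then
\[
|\beta^*(T)-\beta^*(R)|\,w(T)\le|u(T)-\beta^*(R)w(T)|+|u|(T)\,\mathbf 1_{T\text{ inactive}}.
\]
Along a chain of nodes the status changes from active to inactive at most once, so the last terms add up to at most $U$. The other terms are covered by \eqref{eq:var} with $k\le\lceil m/\ell_{i-1}\rceil\le2m/\ell_{i-1}$. Summing over the offsets, tier $i$ contributes at most
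\[
C\,\frac{\ell_{i-1}}{\ell_i}\sqrt{\frac{m\log N}{\ell_{i-1}}}\;U=C\rho\sqrt{m\log N}\;U .
\]

\smallskip\emph{Residuals at inactive nodes.} Each coordinate of $z$ occurs in exactly one $\sigma_R$. By \eqref{eq:bounds}, the sum of $\|\sigma_R\|_W$ over the nodes $R$ contained in a node $Q$ is therefore at most $w(Q)$. If $Q$ is a maximal inactive node, then $w(Q)<|u|(Q)$. These nodes do not overlap, so the total is at most $U$.

\smallskip\emph{Residuals at active nodes.} For $R$ of depth $a<m$, define
\[
\tau_R(\varphi)=\sum_{t\subset R}u(t)\cdot\nabla\big(I_{(a+2)h}\varphi-I_{(a+1)h}\varphi\big)(t).
\]
The gradient here is constant on each node of depth $a+2$. By \eqref{eq:bounds},
\[
\|\tau_R-\beta^*(R)\cdot G_R\|_W\le2\sum_{T\subset R\text{ of depth }a+2}|u(T)-\beta^*(R)w(T)| .
\]
Applying \eqref{eq:var} to even and odd $a$ separately, these terms sum over active $R$ to at most $C\sqrt{m\log N}\,U$.

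It remains to compare $\tau_R$ with $\sigma_R$. By \eqref{eq:detail}, both are combinations of the $d_{j,v}$ with $(a+1)h<j\le(a+2)h$ and $v\in R$. If $v$ is interior to $R$, then $\supp\chi_{j,v}\subset R$, and both coefficients equal $2^{-j}\sigma(\chi_{j,v})$. If $v\in\partial R$, then both are at most $|u|(\supp\chi_{j,v})$ in absolute value. Hence
\[
\sum_{R\text{ of depth }a}\|\sigma_R-\tau_R\|_W\le C\sum_{j>(a+1)h}|u|(A_{a,j}),
\]
where $A_{a,j}$ is the union of the pixels within distance $2^{-j}$ of the lines of $M_{ah}$. A fixed pixel lies in $A_{a,j}$ with probability at most $C2^{ah-j}$, and $u$ does not depend on $\xi$. Summing over $j$ and $a$, the expected total is at most $Cm2^{-h}U\le CU$.

\smallskip Adding the four groups and using $U\le2\|\sigma\|_W$ proves the proposition.
\end{proof}

\section{Sketching the regression cost}\label{sec:sketch}

The cost $\EE(z)$ is a nonlinear function of a long vector. However, it is built from small pieces by $r$ rounds of summing and minimizing, and we show that a linear sketch can follow each round.

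\begin{definition}
A family $\mathcal F$ of functions on $\R^d$ is \textbf{$(s,\varepsilon)$-sketchable} if there is a random $s\times d$ matrix $S$ with the following property. For each $F\in\mathcal F$ there is a decoder that, for every $z$, recovers $F(z)$ from $Sz$ and the random choices, with error at most $\varepsilon\|z\|_1$ and with probability at least $9/10$.
\end{definition}

Taking the median over $O(\log(1/\alpha))$ independent copies lowers the failure probability to $\alpha$. We use this without further comment.

\subsection{Sums}

The next lemma adapts precision sampling \cite{AKO} to Lipschitz functions that need not be norms.

\begin{lemma}\label{lem:sum}
Let $\mathcal F$ be $(s,\varepsilon)$-sketchable with $\varepsilon\le1$. Suppose that its members are nonnegative, vanish at $0$, and are $\Lambda$-Lipschitz for the $\ell_1$ norm, where $\Lambda\ge1$. For $k\ge2$ and $0<\delta\le1/2$, the family of functions
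\[
z=(z_1,\dots,z_k)\longmapsto F_1(z_1)+\dots+F_k(z_k),\qquad F_i\in\mathcal F,
\]
is $(s',\varepsilon+\delta)$-sketchable with $s'\le s\,(\Lambda\delta^{-1}\log (2k))^{O(1)}$. Apart from rows given by Lemma \ref{lem:l1}, each entry of the new matrix is an entry of a copy of the old one times an integer in $[0,100k]$.
\end{lemma}

\begin{proof}
Write $a_i=\|z_i\|_1$, $a=\sum_ia_i$ and $y_i=F_i(z_i)$, so that $\sum_iy_i\le\Lambda a$. Let $\gamma=\delta/(C_1\Lambda)$, with $C_1$ a large constant. An independent application of Lemma \ref{lem:l1} gives the decoder, with probability $0.99$, a number $\tau\in[\gamma^2\Lambda a/2,\ \gamma^2\Lambda a]$. If $\tau=0$, the decoder returns $0$. We may therefore assume $a>0$.

\smallskip\emph{Estimating each term.} Choose independent uniform $t_i\in(0,1)$, and put $g_i=\min(\lceil1/t_i\rceil,100k)$. Since $\mathbb Eg_i\le C\log k$, with probability at least $0.98$ we have
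\[
g_i\ge1/t_i\ \text{ for all }i,\qquad\sum_ig_ia_i\le Ca\log k .
\]
Fix such a choice. Hash the indices independently and uniformly into $B$ buckets. For each bucket store $S(\sum_j g_jz_j)$, where $j$ runs over the indices in that bucket.

Dividing the bucket that contains $i$ by $g_i$ gives $S(z_i+e_i)$, where $\mathbb E\|e_i\|_1\le Ct_ia\log k/B$. By Markov's inequality and the Lipschitz condition, with probability at least $0.8$ the decoder for $F_i$ returns $y_i$ with error at most $\varepsilon a_i+C\Lambda t_ia\log k/B$.

Take $B=\lceil C\gamma^{-3}\log k\rceil$. Repeat the hashing and the choice of $S$ independently $O(\log k)$ times, and take medians. With probability $0.99$ we obtain numbers $\widehat y_i$ such that
\begin{equation}\label{eq:est}
|\widehat y_i-y_i|\le\varepsilon a_i+\gamma\tau t_i\qquad\text{for all }i .
\end{equation}

\smallskip\emph{Estimating the sum.} Let $\psi(y,t)=\max(y,\tau)$ if $y\ge\tau t$, and $\psi(y,t)=0$ otherwise. This function is nondecreasing in $y$. For fixed $y\ge0$ and uniform $t$, it has mean $y$ and variance at most $\tau y$. The decoder returns $\sum_i\psi(\widehat y_i,t_i)$.

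Define the deterministic numbers
\[
y_i^-=\frac{\max(y_i-\varepsilon a_i,0)}{1+\gamma},\qquad y_i^+=\frac{y_i+\varepsilon a_i}{1-\gamma}.
\]
If $\psi(\widehat y_i,t_i)>0$, then $\tau t_i\le\widehat y_i$, and \eqref{eq:est} gives $\widehat y_i\le y_i^+$. If $\psi(y_i^-,t_i)>0$, then $\tau t_i\le y_i^-$, and \eqref{eq:est} gives $\widehat y_i\ge y_i^-$. So whenever \eqref{eq:est} holds,
\[
\sum_i\psi(y_i^-,t_i)\le\sum_i\psi(\widehat y_i,t_i)\le\sum_i\psi(y_i^+,t_i).
\]
Under the unconditioned law of the $t_i$, the two outer sums have means within $\varepsilon a+C\gamma\Lambda a$ of $\sum_iy_i$, and standard deviations at most $C\gamma\Lambda a$. By Chebyshev's inequality, with probability $0.98$ both are within $(\varepsilon+\delta)a$ of $\sum_iy_i$, provided $C_1$ is large enough. The failure probabilities add up to less than $1/10$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
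Let $\Delta\ge4$ and $N=\lceil\log_2\Delta\rceil$. Let $r\ge1$ and $\log_2N\le h\le N$ be integers, and put $m=\lceil N/h\rceil$ and $\gamma_r=1/(2^{r+1}-2)$. There are a random integer matrix $S$, with $2^{O(h)}N^{O(r)}$ rows and entries of $O(rN)$ bits, and a decoder with the following property. For every signed measure $\sigma$ of mass zero on $\{0,\dots,\Delta\}^2$, the decoder computes from $S\sigma$ a number $\widehat d$ such that, with probability at least $2/3$,
\[
\|\sigma\|_W\le\widehat d\le C\,r\,m^{\frac12+\gamma_r}\sqrt{\log N}\;\|\sigma\|_W .
\]
\end{theorem}

\begin{proof}
Fix $\xi$. We first write \eqref{eq:E} as a recursion. For $R$ of tier $i$ and $\beta\in\mathsf B$, define the following functions of $z_R$:
\begin{align*}
H^r_R(\beta)&=\|\sigma_R-\beta\cdot G_R\|_W,\\
F^i_R(\beta)&=\min_{\beta'\in\mathsf B}\big(|\beta'-\beta|\,\|z_R\|_1+H^i_R(\beta')\big),\\
H^i_R(\beta)&=\sum_{T\text{ of tier }i+1,\ T^i=R}F^{i+1}_T(\beta)\qquad(i<r).
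\end{align*}
Then $\EE(z)=\sum_{R\text{ of tier }1}F^1_R(0)$. All these functions are nonnegative and vanish at $z_R=0$.

By \eqref{eq:bounds}, $H^r_R(\beta)$ is $5$-Lipschitz in $z_R$. The sum defining $H^i_R$ involves at most $\ell_i/\ell_{i+1}$ depths, and at each depth the vectors $z_T$ partition $z_R$. By induction, $F^i_R(\beta)$ is Lipschitz with constant at most $9(r-i+1)\ell_i\le9rm$.

Any two nodes of the same depth are related by a translation or a point reflection that preserves all finer triangulations. We use it to identify the coordinates of their vectors $z_R$. For each tier and depth we will construct one matrix that serves all nodes of that depth and all $\beta\in\mathsf B$.

\smallskip\emph{The last tier.} For $R$ of depth $a$, the value $H^r_R(\beta)$ depends on two lists of $O(2^{4h})$ numbers. The first consists of the sums $\sum_{t\subset R}z(t,j,v)$ with $(a+1)h<j\le(a+2)h$. These are linear, and we store them. The second consists of the norms $w(T)=\|z_T\|_1$ for $T\subset R$ of depth $a+2$, which we estimate by Lemma \ref{lem:l1}. So these functions are $(2^{O(h)}N^{O(1)},C\delta)$-sketchable.

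\smallskip\emph{Minima.} Suppose that the functions $H^i_R$ are $(s,\varepsilon)$-sketchable. Since $|\mathsf B|\le N^{O(1)}$, we can estimate $\|z_R\|_1$ and all the $H^i_R(\beta')$ simultaneously. Hence the $F^i_R$ are $(sN^{O(1)},\varepsilon+C\delta)$-sketchable.

\smallskip\emph{Sums.} Suppose that the functions $F^{i+1}_T$ are $(s,\varepsilon)$-sketchable. Apply Lemma \ref{lem:sum} once for each depth in the sum defining $H^i_R$, noting that there are $2^{O(N)}$ nodes. (A sum with a single term needs no sampling.) The $H^i_R$ are then $\big(sN^{O(1)},(\ell_i/\ell_{i+1})(\varepsilon+\delta)\big)$-sketchable. The final sum over the $\lceil m/\ell_1\rceil$ depths of tier $1$ is treated in the same way.

\smallskip By induction, the error parameter at tier $i$ is at most $Cr\ell_i\delta$, and $\EE$ is $(2^{O(h)}N^{O(r)},Crm\delta)$-sketchable. By Lemma \ref{lem:flow}, $\|z\|_1\le12N\|\sigma\|_W$. Since $r,m\le N$, a large enough $C_0$ gives an estimate $\widehat\EE$ with
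\[
|\widehat\EE-\EE(z)|\le\tfrac14\|\sigma\|_W
\]
with probability at least $9/10$.

We also store the $O(4^h)$ numbers $\sigma(\chi_{h,v})$, which determine $\sigma\circ I_h$. The decoder returns
\[
\widehat d=2\|\sigma\circ I_h\|_W+4\widehat\EE .
\]
Proposition \ref{prop:sound} gives $\widehat d\ge\|\sigma\|_W$ and $\widehat d\le5\|\sigma\|_W+4\EE(z)$. Proposition \ref{prop:complete} and Markov's inequality bound $\EE(z)$ with probability $9/10$. Since $\rho\le2m^{\gamma_r}$, this is the required estimate.

Finally, each entry of the matrix acting on $z$ is a product of at most $r$ integers of size $2^{O(N)}$ and at most one rounded Cauchy variable. The remaining rows and the map $\sigma\mapsto z$ have rational entries with a common denominator of size $2^{O(N)}$. Clearing denominators and discarding large Cauchy variables, as explained after Lemma \ref{lem:l1}, gives integer entries of $O(rN)$ bits. The total failure probability is at most $0.21$.
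\end{proof}

\subsection{Consequences of Theorem \ref{thm:main}}

With $h=\lceil\log_2N\rceil$ we have $m\log N\le CN$ and $2^h\le2N$. This gives the statements announced in the introduction.

\begin{corollary}\label{cor:diagrams}
For every $r\ge1$ there is a template sketch on $\DD(n,\Delta)$ with $(\log\Delta)^{O(r)}$ templates, size $(\log\Delta)^{O(r)}\log(2n)$, and distortion $O\big(r(\log\Delta)^{1/2+\gamma_r}\big)$ for $d_{W_1}$. In particular, for large $\Delta$, distortion $O(\sqrt{\log\Delta}\,\log\log\log\Delta)$ is achieved by $(\log\Delta)^{O(\log\log\log\Delta)}$ templates.
\end{corollary}

\begin{proof}
For each row $S_k$ of $S$, let $f_k$ be a template with $f_k(\xx)=S_k(\xx)-S_k(\xx^*)$ at the grid points. The difference of the feature vectors of $D$ and $D'$ is $S\sigma$, where $\sigma$ is the measure in Lemma \ref{lem:reflect}. For the last claim take $r=\lceil\log_2\log_2N\rceil$, so that $N^{\gamma_r}\le C$.
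\end{proof}

Since $S\sigma$ can be updated one point at a time, we also obtain a streaming algorithm.

\begin{corollary}
Fix $\eta>0$. Suppose that red and blue points of a $\Delta\times\Delta$ grid are inserted and deleted in a stream of length $n$, leaving equally many of each color. An algorithm with free access to its random bits can estimate their earth mover's distance within a factor $O_\eta((\log\Delta)^{1/2+\eta})$, in one pass and with $(\log\Delta)^{O_\eta(1)}\log (2n)$ bits of stored state.
\end{corollary}

Larger values of $h$ trade space for accuracy. For $h\ge(\log N)^2$, Theorem \ref{thm:main} uses $2^{O(h)}$ rows and has distortion $O(\sqrt{m\log N}\,\log\log(4m))$. The trade-off of \cite{ABIW} gives $O(m)$ in the same space.

Corollary \ref{cor:diagrams} also gives a rate for the learning problem of \cite{PMK}. Let $F$ be $1$-Lipschitz for $d_{W_1}$, with known values at $D_1,\dots,D_k$. Take medians over $O(\log (2k))$ independent copies of a sketch with distortion $A$. For a new diagram $D$, predict the value $F(D_i)$ at the $D_i$ whose estimated distance to $D$ is least. With probability at least $2/3$ all $k$ estimates are valid, and then the prediction is within $A\min_id_{W_1}(D,D_i)$ of $F(D)$.

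\section{The exponents $p>1$}\label{sec:p}

When $p>1$, a chain of short steps is much cheaper than one long step. The distance between two diagrams then depends on the points they have in common, and a short feature vector cannot remember all of them.

\subsection{A helpful counterexample}

\begin{proposition}\label{prop:lower}
Let $1<p\le\infty$, let $2\le K\le n$ be an integer, and let $\Delta\ge3n$. A template sketch on $\DD(n,\Delta)$ with distortion less than $K^{1-1/p}$ for $d_{W_p}$ has size $\Omega(n/K)$.
\end{proposition}

\begin{proof}
Let $q=\lfloor n/K\rfloor$ and $y_i=(i+2)K$ for $1\le i\le q$. Given bits $b_1,\dots,b_q$, let $D_b$ contain the points $(1,y_i),\dots,(K-1,y_i)$ for each $i$ with $b_i=1$. For an index $i$, put
\[
D=D_b\sqcup\{(0,y_i)\},\qquad D'=D_b\sqcup\{(K,y_i)\}.
\]
Both diagrams lie in $\DD(n,\Delta)$. If $b_i=1$, then shifting row $i$ by one unit shows that $d_{W_p}(D,D')\le K^{1/p}$. If $b_i=0$, then $(0,y_i)$ is at distance at least $K$ from the diagonal and from every point of $D'$, so $d_{W_p}(D,D')\ge K$.

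The feature vectors of $D$ and $D'$ can be computed from that of $D_b$ and the index $i$. So the feature vector of $D_b$ reveals any chosen bit $b_i$ with probability $2/3$. Such a message needs $\Omega(q)$ bits even with shared randomness, by the one-way communication bound for the index problem \cite{KNR}.
\end{proof}

The proof uses only that the features can be updated when a point is added. It therefore also covers features obtained by taking maxima instead of sums.

\subsection{A matching construction}

We use the random quadtree of \cite{IT,CW}, with one change. Its large errors come from short matched pairs that straddle a coarse grid line. We store all points near such lines exactly and let the decoder match them.

\begin{theorem}\label{thm:p}
Let $1<p\le\infty$ and let $2\le K\le n$ be an integer. There is a template sketch on $\DD(n,\Delta)$ of size $O\big((n/K)\log^3(n\Delta)\big)$ with distortion $O_p(K^{1-1/p})$ for $d_{W_p}$. Consequently, if $3n\le\Delta\le n^{O(1)}$ and $C\log^3(n\Delta)\le s\le n$, the best distortion of a template sketch of size $s$ is $(n/s)^{1-1/p}$, up to a factor polylogarithmic in $n$.
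\end{theorem}

\begin{proof}
Let $N=\lceil\log_2\Delta\rceil$. For $0\le j\le N$, partition $\Z^2$ into nested square cells of side $2^j$, all shifted by one uniformly random vector in $\{0,\dots,2^N-1\}^2$. Call a cell \emph{high} if all of its points lie strictly above the diagonal. Let $T_j(D)$ be the vector that counts the points of $D$ in each high cell of side $2^j$. Define
\[
\tau(D,D')=\Big(\sum_j2^{jp}\,\|T_j(D)-T_j(D')\|_1\Big)^{1/p}.
\]
For $p=\infty$, let $\tau(D,D')$ be the largest $2^j$ with $T_j(D)\ne T_j(D')$, and $0$ if there is none.

Match points greedily inside high cells, from small cells to large ones. A high cell of side $2^j$ is left with as many unmatched points as the absolute value of its entry in $T_j(D)-T_j(D')$. If $j<N$ and the parent cell is high, pass these points to the parent, where any match costs at most $2^{j+1}$. Otherwise leave them unmatched, again at cost at most $2^{j+1}$ each. This shows that
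\begin{equation}\label{eq:tree}
d_{W_p}(D,D')\le2\tau(D,D').
\end{equation}

\smallskip\emph{The sketch.} Call $\xx\in\Z^2$ \emph{exposed} if, for some $j$, a point of $\Z^2$ within distance $2^j/K$ of $\xx$ lies in a different cell of side $2^j$. This has probability at most $4(N+1)/K$. So with probability $9/10$, the diagrams $D$ and $D'$ together have at most $k=\lceil80n(N+1)/K\rceil$ exposed points.

We use two groups of templates. The first consists of $O(kN)$ templates that take independent random values in $\{0,1\}$ at exposed points and vanish at the other grid points. Each of them separates two given distinct multisets of exposed points with probability at least $1/2$. There are $2^{O(kN)}$ multisets of size at most $k$, so with probability $0.99$ the decoder recovers the exposed points of both diagrams.

The second group applies Lemma \ref{lem:l1} to each $T_j$, with $O(k)$ rows for each $j$. For any multisets $A\subset D$ and $A'\subset D'$ of exposed points, linearity then gives an estimate $\widehat\tau(A,A')$ of $\tau(D\setminus A,D'\setminus A')$. There are at most $2^k$ such pairs. With probability $0.99$, all these estimates, suitably scaled, lie between the true value and twice that value. In total there are $O(kN)$ features of $O(\log(n\Delta))$ bits each, which gives the stated size.

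The decoder returns
\[
\widehat d=\min_{A,A'}\big(d_{W_p}(A,A')+2\widehat\tau(A,A')\big).
\]
By \eqref{eq:tree} and the subadditivity of $d_{W_p}$ under disjoint union, $\widehat d\ge d_{W_p}(D,D')$.

\smallskip\emph{The upper bound.} Fix an optimal partial matching. Pair each unmatched point with a nearest integer point of the diagonal, which at most doubles its cost. Let $A$ and $A'$ consist of the diagram points in those pairs whose two ends are exposed. Then $d_{W_p}(A,A')\le d_{W_p}(D,D')$.

Consider any other pair, of length $d$. It contributes at most $2$ to $\|T_j(D\setminus A)-T_j(D'\setminus A')\|_1$, and it contributes only if its ends lie in different cells of side $2^j$. That event has probability at most $2d/2^j$. It also forces $2^j<Kd$, since otherwise both ends would be exposed.

For $p=\infty$ this gives $\tau(D\setminus A,D'\setminus A')\le2K\,d_{W_\infty}(D,D')$. For $p<\infty$, the expected contribution of the pair to $\tau(D\setminus A,D'\setminus A')^p$ is at most
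\[
\sum_{2^j<Kd}2^{jp}\,\frac{4d}{2^j}\le\frac{4}{1-2^{1-p}}\,K^{p-1}d^p .
\]
Sum over the pairs and apply Markov's inequality. With probability $9/10$ we get $\tau(D\setminus A,D'\setminus A')\le O_p(K^{1-1/p})\,d_{W_p}(D,D')$, and hence the required bound on $\widehat d$.

The last assertion follows by combining this construction with Proposition \ref{prop:lower}.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the number of template features needed to keep a Wasserstein distance depends sharply on the exponent. For $p>1$ the answer is polynomial in $n$, and Theorem \ref{thm:p} determines it up to logarithms. For $p=1$, polylogarithmically many features give a factor close to $\sqrt{\log\Delta}$. By \cite{GO}, a linear map into $\ell_1$ cannot achieve this for the transport norm with any number of coordinates. The gain therefore comes from the nonlinear way in which the features are decoded.

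Our results do not settle whether polylogarithmic size allows a constant factor for $p=1$, and we do not claim that the exponent $1/2$ is optimal. It comes from the factor $\sqrt k$ in Lemma \ref{lem:entropy}, which cannot be improved: a bounded martingale can move by about $k^{-1/2}$ in each of $k$ steps. Our regression pays for every change of $\beta$, although a change of mean zero is free for the true flow. A better exponent would seem to require a sketch that exploits this difference.

Two further questions remain. We have bounded the length of the feature vectors but not the running time of the decoders, and the decoder in Theorem \ref{thm:p} searches over exponentially many candidates. Also, Proposition \ref{prop:lower} does not apply to feature maps that inspect the whole diagram at once. It would be interesting to know how much shorter such features can be for $1<p\le2$.

\end{document}
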